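\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{{\rm SL}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Mat}{{\rm Mat}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Hybrid subconvexity for sup-norms of cusp forms on ${\rm PGL}(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound Hecke--Maa{\ss} cusp forms for $\Gamma_0(N)\subseteq\SL_n(\Z)$ on the full preimage of a compact subset of $\SL_n(\Z)\backslash\mathcal H_n$, saving powers of the level and of the eigenvalue at the same time. The bound $N^{-\eta}\lambda^{n(n-1)/8-\delta}$ holds unconditionally for all $n$ and $N$. For large $n$ one can take $\delta=(1/32+c)n$ with an absolute constant $c>0$, which is beyond the limit of the Iwaniec--Sarnak method.
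\end{abstract}

\maketitle

\section{Introduction}

\subsection{The main result}

Let $\mathcal H_n=\SL_n(\R)/{\rm SO}(n)$, and let $\Gamma_0(N)$ consist of the matrices in $\SL_n(\Z)$ with last row congruent to $(0,\ldots,0,\ast)$ modulo $N$. We fix an invariant measure on $\mathcal H_n$, so that $\Gamma_0(N)\backslash\mathcal H_n$ has volume $N^{n-1+o(1)}$. By a Hecke--Maa{\ss} cusp form we mean a cuspidal eigenfunction $F$ of the invariant differential operators and of the Hecke operators at the primes not dividing $N$. If $\|F\|_2=1$ and $\lambda_F$ is the Laplace eigenvalue, then a local argument \cite{Sa} gives
\begin{equation}\label{local}
F(z)\ll\lambda_F^{n(n-1)/8}
\end{equation}
on compact sets, uniformly in $N$. One would like to use the Hecke operators to improve this by a power of $\lambda_F$, by a power of $N$, or ideally by both. For large $n$ some restriction on $z$ is unavoidable \cite{BT}.

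For $n=2$ the eigenvalue aspect goes back to Iwaniec and Sarnak \cite{IS}, who saved $\lambda_F^{1/24-\eps}$, and the level aspect to Blomer and Holowinsky \cite{BH}. Hybrid bounds were developed further by Templier \cite{Te} and Saha \cite{Sah}.

For general $n$, Blomer and Maga \cite{BM} replaced \eqref{local} by $N^\eps\lambda_F^{n(n-1)/8-\delta}$ for some $\delta>0$, originally for forms tempered at infinity. Marshall \cite{Ma2} treated a large class of semisimple groups. An explicit exponent for $n=3$ is given in \cite{HNRR}, and Gillman \cite{Gi} found one for all $n$, which decays faster than exponentially in $n$.

Much less is known in the level aspect. Hu \cite{Hu} considered minimal vectors of high prime power level. For newforms of prime level, Toma \cite{To} saved $N^{1/(4n^2)-\eps}$ if $n$ is prime, and $N^{1/(8n)-\eps}$ for all $n$ under the Riemann hypothesis for automorphic $L$-functions. His bounds require the removal of a set of degenerate points, which includes the identity.

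\begin{theorem}\label{thm1}
There are absolute constants $c>0$ and $n_0$ with the following property. Let $n\geq2$ and
$$0<\delta<\delta_n:=\begin{cases}(\frac1{32}+c)\,n,& n\geq n_0,\\[2pt] \frac{n^2}{32(n+2)},& n<n_0.\end{cases}$$
Then there is $\eta=\eta(n,\delta)>0$ such that for every $N\geq1$, every $L^2$-normalized Hecke--Maa{\ss} cusp form $F$ for $\Gamma_0(N)$ and every compact set $\Omega\subseteq\mathcal H_n$,
$$\sup_{z\in\SL_n(\Z)\Omega}|F(z)|\ll_{\Omega,\delta}N^{-\eta}\lambda_F^{\frac{n(n-1)}8-\delta}.$$
\end{theorem}

The form need not be new or tempered at any place, and no point above $\Omega$ is excluded.

To explain the constant $1/32$, put $T\asymp\lambda_F^{1/2}$ and $d=n(n-1)/2$. The natural extension to $\GL(n)$ of the amplifier in \cite{IS} rests on the fact that $|\lambda(p)|^2$ exceeds the adjoint Hecke eigenvalue by one. If it has length $L$ and the geometric side is estimated in absolute value, then even perfect counting gives only $|F(z)|^2\ll T^dL^{-1}+T^{d/2}L^{2n-2}$. This corresponds to
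\begin{equation}\label{barrier}
\delta=\frac{n(n-1)}{16(2n-1)}<\frac n{32},
\end{equation}
which is $1/24$ for $n=2$. For large $n$, Theorem \ref{thm1} improves \eqref{barrier} by a constant factor.

Our values of $c$ and $\eta$ are tiny, and $n_0$ is very large. For $n=2$ the known exponents are better. We do not obtain a saving of order $n^2$.

\subsection{Counting and cancellation}

The eigenvalue aspect needs three ingredients.

First, we show that only $O(M^{n-1+\eps})$ rational matrices of height at most $M$ lie within $M^{-2/n}$ of a translate of ${\rm O}(n)$. Their graphs are almost isotropic for a form of signature $(n,n)$, and we count them with a function of the kind introduced by Eskin, Margulis and Mozes \cite{EMM}.

Second, this count implies a density theorem in the manner of Sarnak and Xue \cite{SX}. Our amplifier is built from products of many small primes, and then the density theorem can replace the Ramanujan conjecture. We use it to count matrices with clustered singular values by running the pre-trace formula backwards, a device that also appears in \cite{BHMM}.

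Third, for the remaining matrices $\gamma=A^{-1}B$ we exploit the oscillation of the kernel by Weyl differencing in the entries of $A$ and $B$. The phase is complicated, but its symmetries determine a large piece of its fifth derivative. This saves a power of $T$ with exponent of order $n^2$, which is what is needed to pass \eqref{barrier}.

In the level aspect, the matrices of small height on the geometric side span a proper subalgebra of $\Mat_n(\Q)$; compare \cite{SV}. At degenerate points this algebra may be parabolic, and then there are too many such matrices. We therefore amplify a suitable Fourier coefficient of $F$ in place of $F(z)$. Cuspidality allows us to choose one whose stabilizer is solvable. All heights are controlled by the argument with a stabilizing chain of subspaces that is due to Blomer and Maga \cite{BM}.

\section{The amplified trace formula}

Put $G=\SL_n(\R)$, $K={\rm SO}(n)$ and $d=n(n-1)/2$, so that $\dim\mathcal H_n=d+n-1$. Functions on $G$ are extended to $\GL_n^+(\R)$ by invariance under positive scalars. We identify $\mathfrak a$ and its dual with the traceless diagonal matrices. An index $\alpha=\{i,j\}$ runs through the $d$ pairs in $\{1,\ldots,n\}$, and $H_\alpha:=|H_i-H_j|$. Implied constants may depend on $n$, $\Omega$, $\eps$ and the parameters $s,\kappa,\theta$ below.

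With $g\in K e^{{\bf H}(g)}U_0$ the Iwasawa decomposition, the spherical function is
\begin{equation}\label{sph}
\varphi_\nu(g)=\int_Ke^{(i\nu-\rho)({\bf H}(gk))}dk.
\end{equation}
A function $f\in C_c^\infty(K\backslash G/K)$ is recovered from $\hat f(\nu)=\int f\varphi_{-\nu}$ by
\begin{equation}\label{inv}
f=\int_{\mathfrak a}\hat f(\nu)\varphi_\nu\frac{d\nu}{|{\bf c}(\nu)|^2},\qquad |{\bf c}(\nu)|^{-2}\ll D(\nu):=\prod_\alpha(1+\nu_\alpha).
\end{equation}
Let $\mu=(\mu_1\geq\ldots\geq\mu_n)$ be the real part of the spectral parameter of $F$, and put $T=2+\|\mu\|\asymp\lambda_F^{1/2}$.

Fix a Paley--Wiener function $h$ with $|h(\nu)|\geq1$ for $\|\Re\nu\|\leq1$, $\|\Im\nu\|\leq\|\rho\|$. Define
$$\hat f_{\mu,j}(\nu)=\sum_{w\in S_n}h(w\nu-\mu)^j,\qquad f_\mu=\sum_{j=1}^{n!}f_{\mu,j}\ast f_{\mu,j}^\ast .$$
These functions are supported in a fixed compact set. On unitary parameters we have $\hat f_\mu\geq0$, and Newton's identities show that $\hat f_\mu(\nu)\gg1$ if in addition $\|\Re\nu-\mu\|\leq1$. By \eqref{inv} and Lemma \ref{spherical} below,
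\begin{equation}\label{decay}
f_\mu(e^H)\ll\min\Big(D(\mu),\ T^d\prod_\alpha(1+TH_\alpha)^{-1/2}\Big).
\end{equation}

We have to bound $F(\sigma z)$ for $\sigma\in\SL_n(\Z)$ and $z$ in a fixed compact subset of $G$. Let $\ell$ be the last row of $\sigma$, and consider the order
$$\mathcal R=\{\gamma\in\Mat_n(\Z)\mid \ell\gamma\in\Z\ell+N\Z^n\}.$$
Replacing $F$ by $F(\sigma\,\cdot)$, we obtain a cusp form for $\Gamma=\mathcal R\cap G$, to be bounded at $z$.

Let $d\omega=|F_\varpi(z)|^2d\varpi$, where $\varpi$ runs through the whole spectrum of $\Gamma\backslash\mathcal H_n$. Let $\mu_\varpi$ be the spectral parameter and $\lambda(m)=\lambda_\varpi(m)$ the $m$-th Hecke eigenvalue, divided by $m^{(n-1)/2}$. For $(ab,N)=1$ the pre-trace formula reads
\begin{equation}\label{pre}
\int\hat f(\mu_\varpi)\overline{\lambda(a)}\lambda(b)\,d\omega=(ab)^{\frac{1-n}2}\sum_{(A,B)}f(z^{-1}A^{-1}Bz).
\end{equation}
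The sum is over pairs of integral matrices with determinants $a$ and $b$, modulo simultaneous left multiplication by $\SL_n(\Z)$, such that $\ell A^{-1}=\ell B^{-1}$ in $\mathbb P^{n-1}(\Z/N\Z)$. For $a=b=m$ we call this sum $\mathcal S_m(f)$. We write $\omega^1$ and $\mathcal S_m^1$ for the same objects at level one. Taking $a=b=1$ and $f=f_\nu$ gives
\begin{equation}\label{weyl}
\omega^1\big(\{\|\Re\mu_\varpi-\nu\|\leq1\}\big)\ll D(\nu),\qquad |F(z)|^2\ll D(\mu).
\end{equation}

The \emph{height} $\hgt(\gamma)$ of a rational matrix is the index of $\{v\in\Z^n\mid v\gamma\in\Z^n\}$ in $\Z^n$. Let $\iota(m)\ll m^{n-1+\eps}$ be the number of sublattices of $\Z^n$ of index $m$. If $\gamma=A^{-1}B$ occurs in \eqref{pre}, then $\hgt(\gamma)\mid a$, and $\gamma$ occurs $\iota(a/\hgt(\gamma))$ times. Put
$$\lambda'(p)=|\lambda(p)|^2-\iota(p)p^{1-n}.$$
For squarefree $m$ coprime to $N$, inclusion and exclusion gives
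\begin{equation}\label{prim}
m^{n-1}\int\hat f(\mu_\varpi)\prod_{p\mid m}\lambda'(p)\,d\omega=\sum_{m'\mid m}\pm\iota\Big(\frac m{m'}\Big)\mathcal S_{m'}(f)=\sum_{\hgt(\gamma)=m}f(z^{-1}\gamma z),
\end{equation}
where $\gamma\in\SL_n(\Q)$ fixes $\ell\in\mathbb P^{n-1}(\Z/N\Z)$. All our amplifiers rest on the alternative
\begin{equation}\label{alt}
|\lambda(p)|\geq1/2\quad\text{or}\quad\lambda'(p)\leq-3/4 .
\end{equation}

Finally, let $r_p\geq1$ be the largest modulus of a Satake parameter of $\varpi$ at $p$. Multiplying $\sum_k\lambda(p^k)X^k$ by the linear factors belonging to the other $n-1$ parameters, we find (cf.\ \cite{Bl})
\begin{equation}\label{satake}
r_p^{k-n+1}\ll\max_{0\leq j<n}|\lambda(p^{k-j})|,\qquad k\geq n-1 .
\end{equation}

\section{Auxiliary lemmas}

We begin with the decay of spherical functions. Bounds of the following shape appear in \cite{DKV} with restrictions on $H$, in \cite{Ma1} for regular $\nu$, in \cite{Li} for $n=3$, and in \cite{LZ} for complex groups. We include a proof of the form that we need.

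\begin{lemma}\label{spherical}
If $H$ and $\Im\nu$ are bounded, then
$$\varphi_\nu(e^H)\ll\sum_{w\in S_n}\prod_\alpha\big(1+(\Re\nu)_\alpha H_{w\alpha}\big)^{-1/2}.$$
\end{lemma}

\emph{Proof.} We may assume that all $h_l=H_l-H_{l+1}$ and $m_j=\Re(\nu_j-\nu_{j+1})$ are non-negative. For a real flag $x=(V_1\subset\ldots\subset V_{n-1})$ with Pl\"ucker coordinates $p_I$ and a diagonal matrix $Z$, put $Z_I=\sum_{a\in I}Z_a$ and
$$\psi_j(Z,x)=\frac12\log\Big(\sum_{|I|=j}e^{2Z_I}p_I^2\Big/\sum_{|I|=j}p_I^2\Big).$$
Then \eqref{sph} is the integral of $\exp\sum_j(i(\nu_j-\nu_{j+1})-1)\psi_j(H,x)$ over all flags. Substituting $e^{t\rho}x$ for $x$ replaces $\psi_j(H,x)$ by $\psi_j(H+t\rho,x)-\psi_j(t\rho,x)$ and introduces the Jacobian $\exp(-2\sum_j\psi_j(t\rho,x))$. The new integral is holomorphic for small $t$ and constant for real $t$. We may therefore take $t=it_0$ with a small fixed $t_0>0$. If $\partial_l$ is the derivative in the direction $E_l=\diag(1_l,0_{n-l})$, we obtain
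$$\varphi_\nu(e^H)\ll\int\exp\Big(-\sum_{j,l}m_jh_l\int_0^1\Im\,\partial_l\psi_j(\tau H+it_0\rho,x)\,d\tau\Big)dx.$$

Give the sets $I$ of size $j$ probabilities $w_I$ proportional to $e^{2\tau H_I}p_I^2$, and put $n_I=|I\cap[1,l]|$. Up to a positive factor $\asymp1$, the imaginary part above is
$$\sum_{I,J}w_Iw_J(n_I-n_J)\sin(2t_0(\rho_I-\rho_J))=4t_0\,{\rm Cov}(n_I,\rho_I)+O(t_0^3\,{\rm Var}(n_I)),$$
because $|n_I-n_J|\leq|n_I-n_J|^2$. The $w_I$ are the principal minors of the orthogonal projection $\Pi$ onto $e^{\tau H}V_j$. Hence ${\rm Cov}(Z_I,Z_I')=\sum_{a<b}(Z_a-Z_b)(Z_a'-Z_b')\Pi_{ab}^2$, and so
$${\rm Cov}(n_I,\rho_I)\geq{\rm Var}(n_I)=\sum_{a\leq l<b}\Pi_{ab}^2=\Delta_{jl}(e^{\tau H}x).$$
Here $\Delta_{jl}(x)$ is the squared length at $V_j$ of the vector field generated by $E_l$ on the Grassmannian. Since $e^{\tau H}$ is bounded and preserves this field, we arrive at
$$\varphi_\nu(e^H)\ll\int\exp\Big(-c'\sum_{j,l}m_jh_l\Delta_{jl}(x)\Big)dx,\qquad c'>0.$$

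Every flag is spanned by the columns of a matrix $wu$, where $w\in S_n$ and $u$ is lower unipotent and bounded. In this chart $V_j$ is the graph of a matrix $(y^{(j)}_{ba})_{a\leq j<b}$. The difference $y^{(j)}_{ba}-u_{ba}$ is a polynomial in the $u_{b'a'}$ with $b'-a'<b-a$. Moreover $\Delta_{jl}\asymp\sum(y_{ba}^{(j)})^2$, summed over those $a\leq j<b$ for which exactly one of $w(a),w(b)$ is at most $l$. For $a<b$ choose $j\in[a,b)$ with $m_j$ maximal, and put $y_{\{a,b\}}=y^{(j)}_{ba}$. Then $u\mapsto(y_\alpha)$ has Jacobian one, and
$$\sum_{j,l}m_jh_l\Delta_{jl}\gg\sum_\alpha(\Re\nu)_\alpha H_{w\alpha}\,y_\alpha^2 .$$
Integration over bounded $y_\alpha$ proves the lemma.
\medskip

For a lattice $\Lambda\subseteq\R^{2n}$ of covolume one, let $1/\beta_j(\Lambda)$ be the smallest covolume of a sublattice of rank $j$. Thus $\beta_0=\beta_{2n}=1$. Put
$$s_j=n-1+|n-j|,\qquad0\leq j\leq2n .$$

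\begin{lemma}\label{sublat}
The number of primitive sublattices of $\Lambda$ of rank $n$ and covolume $O(1)$ is $\ll\big(\max_j\beta_j(\Lambda)^{s_j}\big)^{1+\eps}$.
\end{lemma}

\emph{Proof.} Choose a reduced basis with Gram--Schmidt lengths $a_1\ll\ldots\ll a_{2n}$, so that $\beta_j\asymp(a_1\cdots a_j)^{-1}$. Sort the sublattices into Schubert cells relative to the flag of this basis. A cell is indexed by a set $J$ of $n$ indices. Its Young diagram has a box $(k,l)$ if the $k$-th largest element of $J$ exceeds the $l$-th smallest element outside $J$. The empty diagram gives one sublattice. Otherwise choose a box $(k,l)$ with $k+l$ maximal, and put $\sigma=k+l+\eps$.

We majorize the count by the sum of ${\rm covol}^{-\sigma}$ over the cell. Varying the Gram--Schmidt coefficients in $[-1/2,1/2]$ changes all covolumes by bounded factors, so we may average over them. The average unfolds to a standard intertwining integral. By the Gindikin--Karpelevich formula \cite{La} it equals
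$$\chi_J\prod_{(k',l')}\frac{\xi(\sigma-k'-l'+1)}{\xi(\sigma-k'-l'+2)},\qquad\chi_J=\prod_{j\in J}a_j^{-\sigma}\prod_{i<j,\ i\notin J,\ j\in J}\frac{a_j}{a_i}.$$
Here $\xi$ is the completed zeta function and the first product runs over the boxes. The integral converges because $\sigma>k'+l'$ for every box.

Removing a corner $(k',l')$ replaces some $j\in J$ by $j-1$, and multiplies $\chi_J$ by $(a_j/a_{j-1})^{\sigma-k'-l'+1}\gg1$. So we may pass to the $k\times l$ rectangle, where $\chi_J\ll\beta_{n-k}^l\beta_{n+l}^k\beta_n^\eps$. It remains to note that $l/s_{n-k}+k/s_{n+l}\leq1$ for $k,l<n$. If $l=n$, then $\beta_{n+l}=1$ and $l\leq s_{n-k}$, and similarly if $k=n$.
\medskip

On $\R^{2n}=\R^n\times\R^n$ the quadratic form $x\cdot y$ is preserved by
$$a_t(x,y)=(e^tx,e^{-t}y),\qquad u_X(x,y)=(x+Xy,y)\quad(X^\top=-X).$$
Let $\mathfrak B=[-1,1]^d$ be the unit cube of skew-symmetric matrices. We write $J_g(W)$ for the factor by which $g$ multiplies volumes in a subspace $W$.

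\begin{lemma}\label{contract}
For every subspace $W\subseteq\R^{2n}$ of dimension $j$ and all $t\geq0$ we have $\int_{\mathfrak B}J_{a_tu_X}(W)^{-s_j}dX\ll1$.
\end{lemma}

\emph{Proof.} Passing to the orthogonal complement with respect to $x\cdot y$ does not change the integrand. So assume $1\leq j\leq n$, and put $s=s_j=2n-1-j$ and $R=e^{2t}$. The integrand is proportional to the volume of the $s$-tuples in $W$ that $a_tu_X$ maps into the unit ball. After rescaling by $e^t$, it is $\ll R^{js/2}$ times the volume of the set of $(x,y)\in W^s$ with
$$\|y\|\ll1,\qquad\|x+Xy\|\ll1/R ,$$
where $x$ and $y$ are now $n\times s$ matrices.

Fix such a tuple, and let $1\gg\tau_1\geq\tau_2\geq\ldots$ be its singular values. Those of $y$ satisfy $1+R\tau_l(y)\gg1+R\tau_l$. The difference $X'$ of two admissible $X$ satisfies $\|X'y\|\ll1/R$. Using a basis of singular vectors of $y$, we see that the admissible $X$ have measure $\ll\prod_l(1+R\tau_l)^{l-n}$. The singular values of a $j\times s$ matrix have density $\ll\prod_l\tau_l^{j+s-2l}$, where $l\leq\min(j,s)=\min(j,n-1)$. Hence the integral is
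$$\ll R^{js/2}\prod_lR^{l-n}\int_0^{O(1)}\tau^{n-1-l}d\tau\ll1,$$
since $\sum_l(n-l)=js/2$.

\section{Counting matrices}

\begin{prop}\label{count}
Let $z_1,z_2$ lie in a fixed compact subset of $G$, and let $M\geq1$. The number of $\gamma\in\GL_n(\Q)$ with $\hgt(\gamma)\leq M$ and ${\rm dist}(z_1^{-1}\gamma z_2,K)\ll M^{-2/n}$ is $\ll M^{n-1+\eps}$.
\end{prop}

\emph{Proof.} Put $e^{2t}=M^{2/n}$. The graph of $z_1^{-1}\gamma z_2$ meets $\Z^nz_1\oplus\Z^nz_2$ in a primitive sublattice of covolume $\asymp\hgt(\gamma)$. It is within $O(e^{-2t})$ of a maximal isotropic subspace for $\|x\|^2-\|y\|^2$. After one of finitely many changes of coordinates, the form is $2x\cdot y$ and this subspace is $\{x+X_0y=0\}$ with $X_0\in\frac12\mathfrak B$. For $\|X-X_0\|\ll e^{-2t}$ the map $a_tu_X$ takes our sublattice to one of covolume $\ll Me^{-nt}=1$. These $X$ have measure $\asymp e^{-2dt}=M^{1-n}$. By Lemma \ref{sublat} it suffices to prove
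\begin{equation}\label{nondiv}
\int_{\mathfrak B}\max_j\beta_j(a_tu_X\Lambda)^{s_j}dX\ll e^{\eps t}
\end{equation}
for $\Lambda$ in a compact set. We adapt the method of \cite{EMM}; exponents depending on $j$ also occur in \cite{KKLM}.

Fix a large $\tau$. Choose $\Theta$ such that $|\log J_g(W)|<\Theta$ for all $W$ and all $g=a_\tau u_X$ with $X\in\mathfrak B$. For any $\Lambda$ put $b_j=\log\beta_j-\Theta j(2n-j)$, let $\hat b_j\geq0$ be the least concave majorant of this sequence, and define
$$\mathfrak m(\Lambda)=\max_j\exp(s_j\hat b_j).$$
Call $i$ a vertex if $b_i=\hat b_i$. Recall that primitive sublattices satisfy
$${\rm covol}(A\cap A')\,{\rm covol}(A+A')\leq{\rm covol}(A)\,{\rm covol}(A').$$
At a vertex, $\beta_i^2\geq e^{2\Theta}\beta_{i-l}\beta_{i+l}$ for $l\geq1$. So the minimizing sublattice of rank $i$ is unique, and every other primitive one has covolume at least $e^{2\Theta}$ times as large. For two vertices $i<i'$ we have $\beta_i\beta_{i'}>\beta_{i-l}\beta_{i'+l}$, so their minimizers are nested.

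Fix a minimizer $A_i\subseteq\Lambda$ for each $i$, and let $g=a_\tau u_X$. At each vertex $i$ of $g\Lambda$ the minimizer is $gA_i$, by the choice of $\Theta$. Suppose that the maximum in $\mathfrak m(g\Lambda)$ is attained at $j$, and let $i\leq j\leq i'$ be the nearest vertices of $g\Lambda$. If $i'-i>s_j$, then $s_i,s_{i'}\geq s_j$, and the maximum is also attained at $i$ or $i'$. We may thus assume $i'-i\leq s_j$. Writing $j=\vartheta i+(1-\vartheta)i'$, we get
$$\mathfrak m(g\Lambda)\leq\mathfrak m(\Lambda)\big(J_g(A_i)^\vartheta J_g(A_{i'})^{1-\vartheta}\big)^{-s_j}\leq\mathfrak m(\Lambda)\,\mathbb E\,J_g(W)^{-s_j},$$
where $W$ is a uniformly random real $j$-plane between the spans of $A_i$ and $A_{i'}$. The last step is Jensen's inequality, combined with the change of variables formula on the Grassmannian,
$$\mathbb E\,J_g(W)^{-(i'-i)}=J_g(A_i)^{-(i'-j)}J_g(A_{i'})^{-(j-i)}.$$
Summing over the possible $(i,j,i')$ and using Lemma \ref{contract}, we obtain
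$$\int_{\mathfrak B}\mathfrak m(a_\tau u_X\Lambda)\,dX\leq C\,\mathfrak m(\Lambda)$$
for all $\Lambda$, with $C$ independent of $\tau$.

Now $a_\tau u_{X'}a_tu_X=a_{t+\tau}u_{X+e^{-2t}X'}$. For $X,X'$ uniform in $\mathfrak B$, the sum $X+e^{-2t}X'$ has density at least $4^{-d}$ on $\mathfrak B$. Hence $\int_{\mathfrak B}\mathfrak m(a_tu_X\Lambda)dX\ll_\tau(4^dC)^{t/\tau}$, and \eqref{nondiv} follows on taking $\tau$ large.
\medskip

Let $g\in Ke^HK$ with $H$ bounded and decreasing. The \emph{shape} of $g$ is the tuple of powers of two $t_l$ with $t_l\leq1+T(H_l-H_{l+1})<2t_l$. There are $O(T^\eps)$ shapes. Define $x_\alpha\in[0,1]$ and the mean $x$ of a shape by
$$T^{x_{\{i,j\}}}=\min\big(T,\max_{i\leq l<j}t_l\big)\asymp1+TH_{\{i,j\}},\qquad x=\frac1d\sum_\alpha x_\alpha .$$
By \eqref{decay}, on elements of this shape we have
\begin{equation}\label{size}
f_\mu\ll T^{d-dx/2}.
\end{equation}
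The family $(x_\alpha)$ is ultrametric: on the three pairs in a triple, the maximum is attained at least twice. If $\{1,\ldots,n\}$ is cut into $b$ intervals, at least $(b-1)n/2$ pairs are separated. Applying this to each level set gives
\begin{equation}\label{simple}
\sum_lx_{\{l,l+1\}}\leq\frac2n\,dx .
\end{equation}

\begin{lemma}\label{boundA}
Let $1\leq M\leq T^{an/2}$ with $a\leq1$. The number of $\gamma\in\SL_n(\Q)$ with $\hgt(\gamma)\leq M$ such that $z^{-1}\gamma z$ has a given shape is
$$\ll M^{n-1}T^{a(1+2/n)dx+\eps}.$$
If we only require $\det\gamma\asymp1$, the same holds with an extra factor $M^{2/n}$.
\end{lemma}

\emph{Proof.} Put $R=M^{2/n}$. By the volume formula in polar coordinates, the points of the given shape in $\mathcal H_n$ are covered by $\ll\prod_\alpha(1+RH_\alpha)\prod_l(1+RH_{\{l,l+1\}})$ balls of radius $1/R$. In the second case we also cut the range of the determinant into $O(R)$ intervals. Now use Proposition \ref{count}, the bound $1+RH_\alpha\ll T^{ax_\alpha}$, and \eqref{simple}.

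\begin{lemma}\label{density}
If $k\geq n-1$ and $p^k\leq Y^{n/2}$, then
$$\int_{\|\mu_\varpi\|\leq Y}r_p^{2(k-n+1)}d\omega^1\ll Y^{d+n-1+\eps}.$$
\end{lemma}

\emph{Proof.} Let $f=f_0\ast f_0$, where $f_0\geq0$ is a radial bump function of mass one whose radius is a small multiple of $1/Y$. Then $f\ll Y^{d+n-1}$, and $\hat f$ is non-negative on the spectrum and $\gg1$ for $\|\mu_\varpi\|\leq Y$. For $m\leq Y^{n/2}$, Proposition \ref{count} gives
$$\mathcal S^1_m(f)\ll Y^{d+n-1}\sum_{m'\mid m}\iota(m/m')\,m'^{\,n-1+\eps}\ll m^{n-1}Y^{d+n-1+\eps}.$$
The claim follows from \eqref{pre} and \eqref{satake}.

\begin{lemma}\label{boundB}
There is an absolute constant $c_1>0$ with the following property. Let $n\geq3$, $s\in\mathbb N$, $0<\theta\leq1/32$ and $(2P)^{2s+2n}=T^{n(1/4+\theta)}$. Let $m$ be a product of at most $2s+n$ primes up to $2P$, not necessarily distinct. If $\chi$ is the characteristic function of a shape, then
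$$T^{-dx/2}\mathcal S_m^1(\chi)\ll m^{n-1}T^{dx(2\theta+2/n-c_1(1-x))+\eps}.$$
\end{lemma}

\emph{Proof.} Put $Y=T^b$ with $b=(2+8\theta)/3\leq3/4$, and $u_\alpha=\max(0,1-(1-x_\alpha)/b)$. Then $Y^{u_\alpha}\asymp1+YH_\alpha$, the family $(u_\alpha)$ is ultrametric, and
\begin{equation}\label{xu}
x_\alpha-u_\alpha\geq x_\alpha(1-x_\alpha)/3 .
\end{equation}
Write $|u|=\sum u_\alpha$. By \eqref{simple}, the elements of $\mathfrak a$ of the given shape are covered by $O(T^{2dx/n})$ balls whose radius is a small multiple of $1/Y$. Let $H$ be the centre of one of them.

Let $f_0\geq0$ be a radial bump function of radius $1/Y$ and mass one. Let $f$ be its convolution with the bi-invariant probability measure on $Ke^HK$. A rotation $\exp(X)$ with $X_{ij}\ll Y^{-u_{\{i,j\}}}$ moves the point $e^HK$ by $O(1/Y)$, so $f\gg Y^{d+n-1-|u|}$ on our ball. By \eqref{pre}, the ball contributes
$$\ll m^{n-1}Y^{|u|}\int|\lambda(m)|^2|\varphi_{-\mu_\varpi}(e^H)|\,d\omega_Y,\qquad d\omega_Y=\frac{d\omega^1}{Y^{d+n-1}(1+\|\mu_\varpi\|/Y)^A},$$
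for any fixed large $A$. We apply H\"older's inequality with exponents $4/3$ and $4$.

For $k=\lceil\frac43(2s+n)\rceil+n-1$ we have $(2P)^k\leq Y^{n/2}$ and $|\lambda(m)|^{8/3}\ll1+\sum_{p\mid m}r_p^{2(k-n+1)}$. Hence $\int|\lambda(m)|^{8/3}d\omega_Y\ll T^\eps$ by Lemma \ref{density}.

In the other factor we may restrict to $\|\mu_\varpi\|\leq Y^{1+\eps}$. Write $1+(\Re\mu_\varpi)_\alpha=Y^{v_\alpha+O(\eps)}$ with an ultrametric family $v_\alpha\in[0,1]$. By Lemma \ref{spherical} and \eqref{weyl},
$$\int|\varphi_{-\mu_\varpi}(e^H)|^4d\omega_Y\ll T^\eps\max_v\prod_\alpha Y^{v_\alpha-1-2\max(0,u_\alpha+v_\alpha-1)}=T^\eps\,Y^{-|u|-\mathcal G},$$
where $\mathcal G=\min_v\sum_\alpha|u_\alpha+v_\alpha-1|$ and $v$ runs over all ultrametric families. Since $3b/4=1/2+2\theta$, we obtain with $\Delta=\sum(x_\alpha-u_\alpha)$ that
$$T^{-dx/2}\mathcal S_m^1(\chi)\ll m^{n-1}T^{dx(2\theta+2/n)-\Delta/2-\mathcal G/6+\eps}.$$

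It remains to show $\Delta+\mathcal G\gg dx(1-x)$; from now on the constants are absolute. In a triple, let $\alpha$ be a pair with $u_\alpha$ minimal. On both other pairs $u$ is maximal, and one of them, say $\alpha'$, has $v_{\alpha'}\geq v_\alpha$. So the sum of $|u+v-1|$ over the triple is at least $u_{\alpha'}-u_\alpha$, the oscillation of $u$ there. Summing over triples, we find that $\sum|u_\alpha-u_{\alpha'}|$, taken over intersecting pairs, is $O(n\mathcal G)$. Two disjoint pairs $\{i,j\}$ and $\{k,l\}$ both intersect $\{i,k\}$. Hence the sum over all $\alpha,\alpha'$ is $O(n^2\mathcal G)$, and $\sum_\alpha|u_\alpha-|u|/d|\ll\mathcal G$. By \eqref{xu},
$$dx(1-x)\leq\sum_\alpha x_\alpha(1-x_\alpha)+\sum_\alpha|x_\alpha-x|\leq5\Delta+O(\mathcal G),$$
as required.

\section{An exponential sum}

In this section $\kappa>0$ is a sufficiently small absolute constant, $n\geq\kappa^{-2}$, and $T$ is large. All $O$-constants in exponents are absolute. We assume that
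\begin{equation}\label{spread}
\mu_{\lfloor n/5\rfloor}-\mu_{n+1-\lfloor n/5\rfloor}\geq T^{1-\kappa}.
\end{equation}

We regard $f_\mu$ as a function of $Q=g^\top g$. Take a smooth partition of unity on its support by $T^{O(\kappa n^2)}$ non-negative functions $\chi$, each living on a ball of radius $T^{-5\kappa}$ and having $j$-th derivatives $\ll T^{5j\kappa}$. Call a ball \emph{regular} if at most $\kappa n^2$ pairs of eigenvalues of its centre are within $nT^{-\kappa}$ of each other. This splits $f_\mu=f_{\rm reg}+f_{\rm sing}$. Every shape that meets the support of $f_{\rm sing}$ satisfies
\begin{equation}\label{sing}
1-x\geq\kappa^2 .
\end{equation}
Near a regular ball we have $f_\mu\ll T^{d/2+O(\kappa n^2)}$ by \eqref{decay}. Such a ball may still meet walls, so we first express $f_\mu$ in terms of smooth phases.

\begin{lemma}\label{phases}
On a regular ball we have, for every $A>0$,
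$$f_\mu(g)=\int c(\xi)e^{i\Phi_\xi(g)}d\xi+O_A(T^{-A}),\qquad\int|c(\xi)|\,d\xi\ll T^{d/2+O(\kappa n^2)}.$$
Each $\Phi_\xi$ is a real function of $Q=g^\top g$, defined for all $Q$ within $O(T^{-5\kappa})$ of the centre, with $j$-th derivatives $\ll T^{1+j\kappa}$. At each point the differential of $X\mapsto\Phi_\xi((1+X)g)$ is $\tr(\nu X)$, where $\nu$ is symmetric and within $O(T^{1-2\kappa})$ of a $K$-conjugate of $\mu$.
\end{lemma}

\emph{Proof.} Let $Q_0=g_0^\top g_0$ be the centre. Cut its spectrum at all gaps larger than $T^{-\kappa}$, and let $\mathcal B$ be the space of symmetric matrices that are block diagonal for the resulting decomposition of $\R^n$. Then $\dim\mathcal B\leq\kappa n^2+n$.

Let $\Pi_b(Q)$ be the spectral projections of $Q$ belonging to these clusters. Put $U=\sum_b\Pi_b(Q)\Pi_b(Q_0)$, $O=U(U^\top U)^{-1/2}$ and $Q^\flat=O^\top QO$. Then $Q^\flat\in\mathcal B$ is orthogonally conjugate to $Q$. The map $Q\mapsto Q^\flat$ is holomorphic and bounded on a complex ball of radius $\gg T^{-\kappa}$ about $Q_0$. Its differential at $Q_0$ is the orthogonal projection onto $\mathcal B$, and at distance $O(T^{-5\kappa})$ the differential differs from this by $O(T^{-3\kappa})$.

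Cut off $f_\mu|_{\mathcal B}$ smoothly at a multiple of the radius $T^{-5\kappa}$, and let $c(\xi)$, $\xi\in\mathcal B$, be the Fourier transform. Since $f_\mu(Q)=f_\mu(Q^\flat)$, we get the required expansion with $\Phi_\xi=\tr(\xi Q^\flat)$ and $c(\xi)\ll T^{d/2+O(\kappa n^2)}$. The matrix $\nu$ equals $2g_0\xi g_0^\top+O(T^{-3\kappa}\|\xi\|)$. So it suffices to show that $c(\xi)\ll_A(T+\|\xi\|)^{-A}$ if $2g_0\xi g_0^\top$ has distance at least $T^{1-2\kappa}$ from the conjugates of $\mu$. The other $\xi$ have norm $O(T)$ and fill a volume $T^{O(\kappa n^2)}$.

Use $Q^\flat$ and the off-block part of $Q$ as coordinates, and average over the latter against a bump function of radius $T^{-5\kappa}$. This writes $c(\xi)$ as an integral over $Q$. Insert \eqref{inv} and \eqref{sph}. Up to a negligible error, the spectral variable $\nu'$ is within $(T+\|\xi\|)^\kappa$ of a permutation of $\mu$. For fixed $\nu'$ and $k$ the phase is $\nu'({\bf H}(gk))-\Phi_\xi(g)$. The differential of the first term in the direction $(1+X)g$ is $\tr(k'\nu'k'^{-1}X)$, where $k'$ is the $K$-component of $gk$. Hence the phase has gradient $\gg T^{-2\kappa}(T+\|\xi\|)$ and $j$-th derivatives $\ll T^{j\kappa}(T+\|\xi\|)$. Repeated integration by parts finishes the proof.

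\begin{prop}\label{regular}
If \eqref{spread} holds, $(m,N)=1$ and $m\leq T^{n(1/4+\kappa)}$, then $\mathcal S_m(f_{\rm reg})\ll m^{n-1}T^{d-n}$.
\end{prop}

\emph{Proof.} \emph{Step 1: reductions.} The congruence condition in \eqref{pre} is the expectation of $\epsilon(\ell A^{-1})\epsilon(\ell B^{-1})$ for independent random signs $\epsilon$ on $\mathbb P^{n-1}(\Z/N\Z)$. In each class choose $A$ with reduced rows, and fix their dyadic lengths $N_1\leq\ldots\leq N_n$. Then $\prod N_i\asymp m$, the matrix $\diag(N_i)^{-1}A$ and its inverse are bounded, and the $i$-th row of $B$ is $O(N_i)$. By Lemma \ref{phases} we are led to sums
$$\Sigma=\sum_{A,B}a(A)b(B)\chi(g)e^{i\Phi(g)},\qquad g=z^{-1}A^{-1}Bz,$$
with $O(m^{2n})$ terms. The weights $|a|,|b|\leq1$ contain the determinant conditions and the choice of representatives. It suffices to prove
\begin{equation}\label{goal}
\Sigma\ll m^{n-1}T^{n^2/4-\sqrt\kappa\,n^2+O(\kappa n^2)}.
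\end{equation}

This is trivial for $m\leq T^{n(1/4-\sqrt\kappa)}$. Next, the class of $A$ depends on each row only modulo the earlier rows, so there are $\ll m^n\prod_{i<j}N_i/N_j$ choices for $A$. Thus \eqref{goal} is also trivial if $\prod_{i<j}N_j/N_i\geq T^{\sqrt\kappa\,n^2}$. In the remaining case all but at most $k:=\lfloor n/10\rfloor$ of the indices $i$ satisfy
$$N_i=T^{1/4+O(\sqrt\kappa)} .$$
Call these rows good. Fix the other rows of $A$ and $B$, and split the good entries into cubes of side $Z=T^{1/18}$. Let $\Sigma'$ be the average of the summand over one cube, which we may assume to contain a non-zero term $(A_0,B_0)$. We shall show that $\Sigma'\ll T^{-10^{-7}n^2}$, which implies \eqref{goal}.

\emph{Step 2: differencing.} In the good entries, the $j$-th derivatives of $\chi$ and $\Phi/T$ are $\ll T^{-j/4+O(j\sqrt\kappa)}$. Let $\Phi_5$ be the Taylor polynomial of degree five at $(A_0,B_0)$. All derivatives of $\chi e^{i(\Phi-\Phi_5)}$ are bounded at scale $Z$. Expanding this function into a Fourier series and changing $a$ and $b$, we may replace $\chi e^{i\Phi}$ by $e^{i\Phi_5}$.

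Apply Cauchy's inequality with a shift $X_1$ of $B$ alone, and then with a shift $X_2$ of $A$ alone. This removes both weights. Apply it twice more with shifts $X_3,X_4$ of all good entries. The phase is now linear, and summing geometric series gives
$$|\Sigma'|^{16}\ll\mathop{\mathbb E}_{\|X_i\|_\infty\leq Z}\ \prod_e\min\Big(1,\frac1{Z\|\frac1{2\pi}\Phi^{(5)}(X_1,X_2,X_3,X_4,e)\|_{\R/\Z}}\Big).$$
Here $e$ runs through the coordinate vectors, and $\Phi^{(5)}$ is the fifth differential at $(A_0,B_0)$. As in \cite[Section 2]{Bi}, sort the $X_4$ according to the cube of side $1/Z$ containing the vector of fractional parts, and take differences. It follows that $|\Sigma'|^{16}$ is at most $T^\eps$ times the proportion of integral $X_i\ll Z$ for which all the distances $\|\cdot\|_{\R/\Z}$ above are at most $1/Z$.

Since $Z^4T^{-1/4}=T^{-1/36}$, these distances are absolute values. Moving the $X_i$ by $O(1)$ changes them by $o(1/Z)$. We may therefore let the $X_i$ be real, subject to $\|\Phi^{(5)}(X_1,\ldots,X_4,\cdot)\|\ll1/Z$.

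Put $g_1=(A_0z)^{-1}B_0z$, and introduce linear coordinates $(V,U)$ by
$$Az=A_0z(1+V),\qquad Bz=A_0z(1+U)g_1 .$$
Then $V$ and $U$ run through the matrices whose columns lie in a fixed subspace $E$ of dimension at least $n-k$. This change of coordinates has singular values $T^{-1/4+O(\sqrt\kappa)}$. With $\Psi(h)=\Phi(hg_1)/T$, let $\Lambda$ be the fifth differential of $\Psi((1+V)^{-1}(1+U))$ at the origin. As $Z^5T^{-1/4}=T^{1/36}$, rescaling gives
\begin{equation}\label{prob}
|\Sigma'|^{16}\ll T^{O(\sqrt\kappa\,n^2)}\,\mathbb P\big(\|\Lambda(X_1,X_2,X_3,X_4,\cdot)\|\leq T^{-1/40}\big).
\end{equation}
Here the $X_i$ are independent standard Gaussian vectors, with $V=0$ for $X_1$ and $U=0$ for $X_2$. The event is symmetric and convex in each $X_i$. By Anderson's inequality \cite{An}, translating such a set cannot increase its Gaussian measure. So the probability does not decrease if each $X_i$ is restricted to a subspace.

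\emph{Step 3: the fifth differential.} We have $d\Psi_1(X)=\tr(\nu X)$, where $T\nu$ is as in Lemma \ref{phases}. Diagonalize the compression of $\nu$ to $E$. Let $E_1$ and $E_5$ belong to its $k$ largest and $k$ smallest eigenvalues, and let $\nu_1,\nu_5$ be the corresponding blocks. By interlacing and \eqref{spread}, these two sets of eigenvalues are at distance at least $T^{-\kappa}/2$. Choose $E_2,E_3,E_4\subseteq E$ of dimension $k$ such that all five spaces are mutually orthogonal.

Take linear maps $Y_1:E_5\to E_1$ and $Y_i:E_{i-1}\to E_i$ for $2\leq i\leq5$, acting on columns and extended by zero. Put $\zeta=Y_1-Y_1^\top$ and
$$X_1=(0,\zeta),\qquad X_2=(Y_2,0),\qquad X_i=(Y_i,Y_i)\quad(i=3,4,5).$$
We evaluate at $(V,U)=\sum t_iX_i$, working modulo all $t_i^2$. Let $h=(1+t_3Y_3+t_4Y_4+t_5Y_5)^{-1}$. Since $h\zeta=\zeta$,
$$(1+V)^{-1}(1+U)=(1-t_2hY_2)(1+t_1\zeta).$$
As $\Psi$ is left $K$-invariant, we may multiply on the left by $1-t_1\zeta$. Hence the value of $\Psi$ is
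$$\Psi(1)-t_2\tr(\nu hY_2)+t_1t_2\tr([\nu,\zeta]hY_2).$$
The coefficient of $t_3t_4t_5$ in $h$ is $-Y_5Y_4Y_3$, and therefore
$$\Lambda(X_1,\ldots,X_5)=-\tr(Y_5Y_4Y_3Y_2Y_1'),\qquad Y_1'=\nu_1Y_1-Y_1\nu_5 .$$

The event in \eqref{prob} thus forces $\|Y_4Y_3Y_2Y_1'\|\ll T^{-1/40}$. Then one of the four factors has at least $k/4$ singular values $\ll T^{-1/160}$. A Gaussian $k\times k$ matrix has $j$ singular values below $\tau$ with probability $O(\tau^{j^2})$, and the density of $Y_1'$ is $O(T^{\kappa k^2})$ times a fixed Gaussian density. We conclude that
$$|\Sigma'|^{16}\ll T^{-k^2/2560+O(\sqrt\kappa\,n^2)}.$$
Since $k\geq n/11$, this is the required bound.

\section{A recursive argument}

This section treats the level aspect. It does not use Sections 4 and 5.

\begin{prop}\label{level}
There is $\eta_0=\eta_0(n)>0$ such that $F(z)\ll N^{-\eta_0}$ whenever $T\leq N^{\eta_0}$.
\end{prop}

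Let $D_0$ be large in terms of $n$, put $\eta_0=D_0^{-n^2-1}$, and assume that $N$ is large. Let $\mathcal A(X)$ be the $\Q$-span of the elements of $\mathcal R$ of norm at most $X$. Along the sequence $X=N^{\eta_0D_0^j}$, $0\leq j\leq n^2$, these spaces cannot increase at every step. So we can fix $X$ with
$$T\leq N^{\eta_0}\leq X\leq N^{1/D_0},\qquad\mathcal A:=\mathcal A(X)=\mathcal A(X^{D_0}).$$
The letter $C$ denotes varying constants that depend on $n$ but not on $D_0$. A rational number, matrix or subspace is \emph{small} if it can be described by integers of size at most $X^C$. Matrices act on the right on $V=\Q^n$.

\begin{lemma}\label{algebra}
There are a small subspace $0\neq W\subseteq V$ and a small commutative algebra $E\subseteq{\rm End}(W)$ such that
$$\mathcal A=\{\gamma\mid W\gamma\subseteq W,\ \gamma|_W\in E\}.$$
Moreover $q_0(\mathcal A\cap\Mat_n(\Z))\subseteq\mathcal R$ for a small positive integer $q_0$.
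\end{lemma}

\emph{Proof.} Choose a basis $\gamma_i\in\mathcal R$ of $\mathcal A$ with norms at most $X$. This gives $q_0$, and $\mathcal A$ is an algebra because $\gamma_i\gamma_j\in\mathcal A(X^{D_0})$. The matrices $\gamma_a[\gamma_i,\gamma_j]\gamma_b$ span a two-sided ideal. Let $W$ be their common kernel. Then $\mathcal A$ acts on $W$ through a commutative algebra $E$.

As $\mathcal R$ acts on $\ell$ modulo $N$ by scalars, each column $\xi$ of these matrices satisfies $\ell\xi\equiv0\pmod N$. If $W=0$, then $n$ of the columns have a small non-zero determinant divisible by $N$, which is impossible. Finally, the columns $\xi$ span the annihilator of $W$. Their products with the standard row vectors are small elements of $\mathcal R$, and hence lie in $\mathcal A$. So $\mathcal A$ contains every matrix that vanishes on $W$.
\medskip

We view $F$ as a function on $\GL_n(\Q)\R_{>0}\backslash\GL_n(\A)/K\hat{\mathcal R}^\times=\Gamma\backslash\mathcal H_n$. Consider a rational flag $0=V_0\subset V_1\subset\ldots\subset V_t=V$ with graded pieces ${\rm gr}_i$ and unipotent radical $U$. For $u\in U$ the matrix $u-1$ induces maps $u_i:{\rm gr}_{i+1}\to{\rm gr}_i$. Rational maps $y_i:{\rm gr}_i\to{\rm gr}_{i+1}$ define
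$$\psi(u)=e_\A\Big(\sum_i\tr(u_iy_i)\Big),\qquad F_\psi(g)=\int_{U(\Q)\backslash U(\A)}F(ug)\overline{\psi(u)}\,du,$$
where $e_\A$ is the standard character of $\Q\backslash\A$. If the flag is small and $U(\Q)\subseteq\mathcal A$, then by Lemma \ref{algebra} we can integrate over a fundamental domain on which
\begin{equation}\label{domain}
\|u_\infty\|\leq X^C,\qquad u_{\rm fin}\in\hat{\mathcal R}^\times .
\end{equation}
The next lemma is a variant of the expansion of Piatetski-Shapiro and Shalika.

\begin{lemma}\label{fourier}
If $|F(z)|\geq1/X$, then there are a small flag with $V_1=W$ and small surjective maps $y_i$ such that $|F_\psi(z)|\geq X^{-C}$.
\end{lemma}

\emph{Proof.} Since $F$ is a bounded multiple of $F\ast f_\mu$, its derivatives of order at most $n^2$ are $\ll X^C$ at all $g\in G$ with $\|g\|\leq X^C$.

Suppose that $|F_\psi(z)|\geq X^{-C}$ for a small flag $V_1\subset\ldots\subset V_i\subset V$ and small maps, where $y_1,\ldots,y_{i-1}$ are surjective and $y_i:{\rm gr}_i\to V/V_i$ is non-zero. Let $V_{i+1}/V_i$ be the image of $y_i$. At the start, take $i=0$, $F_\psi=F$ and $V_1=W$. If $V_{i+1}=V$, we are done.

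Otherwise insert $V_{i+1}$ into the flag. The new radical $U'$ acts trivially on $W$, so $U'(\Q)\subseteq\mathcal A$. The extensions of $\psi$ to $U'$ correspond to the maps $y_{i+1}:{\rm gr}_{i+1}\to V/V_{i+1}$, and $F_\psi(z)$ is the sum of the associated coefficients. The term $y_{i+1}=0$ vanishes by cuspidality. This sum is the Fourier series of a function on a real torus with small periods and with derivatives $\ll X^C$ up to order $n^2$. So for some small $y_{i+1}\neq0$ the coefficient is at least $X^{-C}$. After at most $n$ steps the process ends.
\medskip

To prove Proposition \ref{level} we assume $|F(z)|\geq1/X$ and derive a contradiction. Take $(U,\psi)$ from Lemma \ref{fourier}, with $y_1=0$ if $W=V$. Put $k=\dim W$ and
$$\mathfrak J=\{e\in E\text{ nilpotent}\mid ey_1=0\}.$$
For $0\neq W_0\subsetneq W$ let $\mathfrak n(W_0)={\rm Hom}(W/W_0,W_0)\subseteq{\rm End}(W)$.

We speak of the \emph{exceptional case} if $\mathfrak J$ contains some $\mathfrak n(W_0)$. Then $E=\Q+\mathfrak n(W_0)$ by commutativity, $W_0$ is small, and $y_1$ vanishes on $W_0$. In this case we insert $W_0$ into the flag and expand once more as above. This replaces $(U,\psi)$ by a pair with an additional small map $y_0:W_0\to W/W_0$, again non-zero by cuspidality. We still have $U(\Q)\subseteq\mathcal A$ and $|F_\psi(z)|\geq X^{-C}$.

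Put $L=X^{D_0/10}$. Primes in $[L,2L]$ divide no small non-zero integer, so all our linear data have good reduction there. With $K_p=\GL_n(\Z_p)$ put
$$t_p=p^{\frac{1-n}2}{\bf 1}_{K_p\diag(p,1,\ldots,1)K_p},\qquad t_p'=t_p\ast t_p^\ast-\iota(p)p^{1-n}{\bf 1}_{K_p}.$$
Thus $t_p'$ is $p^{1-n}$ times the characteristic function of the double coset of $\diag(p,1,\ldots,1,1/p)$. By \eqref{alt} there is a set $\mathcal P$ of $\gg L/\log L$ primes $p\nmid N$ in $[L,2L]$ on which one of the two choices $\tau_p=t_p$, $\tau_p=t_p'$ has eigenvalue of modulus at least $1/2$ on $F$.

Choose $j$ such that $f_{\mu,j}$ has eigenvalue $\gg1$ on $F$. Put $\phi=f_{\mu,j}\otimes{\bf 1}_{\hat{\mathcal R}^\times}$, extended by zero to negative determinants at infinity, and $\phi_{pq}=\phi\ast\phi^\ast\ast\tau_p\ast\tau_q^\ast$. Convolve $F$ with $\sum_p\epsilon_p\,\phi\ast\tau_p$ for suitable $|\epsilon_p|=1$, take the $\psi$-coefficient, and apply Cauchy's inequality on $\Gamma\backslash\mathcal H_n$. This gives
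\begin{equation}\label{bessel}
|\mathcal P|^2|F_\psi(z)|^2\ll\sum_{p,q\in\mathcal P}|I(p,q)|,
\end{equation}
where, with $u,u'$ running over $U(\Q)\backslash U(\A)$,
$$I(p,q)=\iint\sum_{\gamma\in\GL_n(\Q)}\phi_{pq}(z^{-1}u^{-1}\gamma u'z)\overline{\psi(u)}\psi(u')\,du\,du'.$$

\begin{lemma}\label{geometric}
We have $I(p,p)\ll X^C$, and $I(p,q)\ll X^C/L$ for $p\neq q$.
\end{lemma}

\emph{Proof.} By \eqref{domain}, any contributing $\gamma$ has $(pq)^2\gamma\in\mathcal R$ of norm $\ll X^CL^4$. So we may restrict to $\gamma\in\mathcal A^\times$, and then $\gamma$ preserves $V_1$. The double coset $U(\Q)\gamma U(\Q)$ contributes zero unless $\psi(\gamma^{-1}u\gamma)=\psi(u)$ on $U\cap\gamma U\gamma^{-1}$. If $\gamma$ preserves $V_i$, this condition on $1+{\rm Hom}(V/V_i,V_i)$ says that $\gamma$ commutes with the map $V_i\to V/V_i$ induced by $y_i$. Then $\gamma$ preserves $V_{i+1}$ too.

By induction we may restrict to the group $S$ of those $\gamma\in\mathcal A^\times$ that preserve all $V_i$ and commute with all $y_i$, $i\geq1$. Since the $y_i$ are surjective, $\gamma|_W$ determines the action on every ${\rm gr}_i$. So $S/U(\Q)$ embeds in $E^\times$, and in the exceptional case $S=\Q^\times U(\Q)$. In particular $S$ is solvable and normalizes $(U,\psi)$.

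\emph{The diagonal.} Consider the vector
$$g\mapsto\int\sum_{\gamma\in S}\phi(z^{-1}u^{-1}\gamma g)\overline{\psi(u)}\,du$$
in $L^2(S\R_{>0}\backslash\GL_n(\A))$. Its norm is trivially $\ll X^C$, and $I(p,p)$ is the squared norm of its convolution with $\tau_p$. Since $S$ is amenable, this space is weakly contained in the regular representation, where $\tau_p$ has norm $O(1)$. This proves the first bound.

\emph{Local factors.} Let $p\neq q$. In a small basis of $\Z^n$ adapted to the flag, represent $S/U(\Q)$ by block diagonal matrices $x=(x_i)$. Then
$$I(p,q)=\sum_x\int_{U(\A)}\phi_{pq}(z^{-1}xuz)\psi(u)\,du .$$
For a non-zero term, $x\in K_v$ at all primes $v\neq p,q$, its entries are $\ll X^C$, and its complex eigenvalues have modulus $\asymp1$. By the product formula, the modular characters of the parabolic satisfy $\delta_p(x)\delta_q(x)\asymp1$. Hence
$$I(p,q)\ll X^C\sum_xc_p(x)c_q(x),\qquad c_v(x)=\delta_v(x)^{1/2}\Big|\int_{U(\Q_v)}\tau(xu)\psi(u)\,du\Big|,$$
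where $\tau$ is $\tau_p$ or $\tau_q^\ast$.

We claim that $c_v(x)\ll1/v$ for $x\in K_v$. Only $\tau=t_v'$ needs an argument, and we may take $x=1$. Now $v^{n-1}(t_v\ast t_v^\ast)(u)$ counts the pairs of lattices $\Lambda,\Lambda'$ containing $\Z_v^n$ with index $v$ such that $\Lambda u=\Lambda'$. Such a lattice is a line modulo $v$, and determines a line in some graded piece ${\rm gr}_i$, of dimension $n_i$ say. (In the exceptional case we use the refined flag here.) Two lattices are equivalent under $U(\Q_v)$ exactly if they determine the same line, and then they are equivalent under $U(\Z_v)$.

Each class has $v^{\dim V_{i-1}}$ elements, and the stabilizer of an element has volume $v^{n-\dim V_i-\dim V_{i-1}}$. The character $\psi$ is trivial on this stabilizer exactly if $y_i$ kills the line. So the class contributes $v^{1-n_i}$ to $\int(t_v\ast t_v^\ast)\psi$ in that case, and zero otherwise. The last graded piece therefore contributes $1+O(1/v)$. Every other piece contributes $O(1/v)$, as $y_i\not\equiv0\pmod v$. Subtracting $\iota(v)v^{1-n}$ proves the claim.

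A scalar $x$ can contribute only if $x=\pm1$. So the claim settles the exceptional case and the case $k=1$, which we now exclude.

For $x\notin K_v$ we drop $\psi$, so that $c_v$ is bounded by the constant term of $\tau$. The constant term is a $\ast$-homomorphism, and it sends $t_v$ to the sum of the corresponding operators on the blocks. Since the $y_i$ are surjective modulo $v$, all blocks are $v$-integral if $x_1$ is, and likewise for the inverses. It follows that the blocks $x_i$ with $i\geq2$ are units at $v$, that $x_1$ lies in the double coset of $\GL_k$ of the same type as $\tau$, and that
\begin{equation}\label{cv}
c_v(x)\leq v^{(1-k)/2}\quad(\tau=t_v,t_v^\ast),\qquad c_v(x)\leq v^{1-k}\quad(\tau=t_v').
\end{equation}

\emph{Counting.} Let $\mathcal O=E\cap{\rm End}(W\cap\Z^n)$. If $k=2$ and $E$ is a quadratic field or $\Q\times\Q$, then $pq\,x_1\in\mathcal O$ has norm dividing $(pq)^3$ and conjugates of modulus $\asymp pq$. There are $O(1)$ such elements, and we are done.

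In the other cases we consider the residues $\pi_v=vx_1\bmod v$ in $\mathcal O/v\mathcal O$. The pair $(\pi_p,\pi_q)$ determines $x$ up to $O(X^C)$ choices. A non-zero residue has rank one and satisfies $\pi_vy_1=0$. We show that there are $O(v^{k-2})$ possibilities for it.

If $\pi_v$ is not nilpotent, it is a multiple of one of at most $k$ idempotents of rank one. This gives $O(v)$ choices, and can now only happen for $k\geq3$. If $\pi_v$ is nilpotent, it lies in the kernel of the trace form, and hence in the reduction of $\mathfrak J$. Choose a small complete flag $(W_i)$ of $W$ for which $\mathfrak J$ is strictly triangular. Having rank one, $\pi_v$ lies in the reduction of some $\mathfrak n(W_i)$. As we are not in the exceptional case, it lies in a fixed hyperplane of this space, which contains $O(v^{k-2})$ matrices of rank one.

For $\tau_p=t_p$ we have $\pi_p=0$, and \eqref{cv} gives $\sum_xc_pc_q\ll X^Cq^{k-2}(pq)^{(1-k)/2}\ll X^C/L$. For $\tau_p=t_p'$ we get $\sum_xc_pc_q\ll X^C\prod_{v=p,q}(v^{-1}+v^{k-2}v^{1-k})\ll X^C/L^2$. This proves the lemma.
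\medskip

By \eqref{bessel} and Lemma \ref{geometric} we have $L/(\log L)^2\ll X^C$, which is false for large $D_0$. Hence $|F(z)|<1/X\leq N^{-\eta_0}$, and Proposition \ref{level} follows.

\section{Completion of the proof of Theorem \ref{thm1}}

Fix $\kappa$ as in Section 5. Choose absolute constants $0<\theta\leq\min(\kappa,1/32)$ and $n_0\geq\kappa^{-2}$ with
\begin{equation}\label{choice}
4\theta+4/n_0\leq c_1\kappa^2 .
\end{equation}
Put $a=1/2+2\theta$ for $n\geq n_0$, and $a=n/(2n+4)$ otherwise. With $c=\theta/8$ we have $\delta_n=an/16$. We first prove
\begin{equation}\label{eigen}
F(z)\ll N^\eps\lambda_F^{d/4-\delta_n+\eps}.
\end{equation}
Fix a large integer $s$, and define $P$ by $(2P)^{2s+2n}=T^{an/2}$. Since $s$ is arbitrary, it suffices to show
\begin{equation}\label{last}
|F(z)|^2\ll N^\eps T^{d+\eps}P^{-s}.
\end{equation}

This follows from \eqref{weyl} if $P\ll(\log3N)^2$. It also follows from \eqref{weyl} if $n\geq n_0$ and \eqref{spread} fails, for then $D(\mu)\ll T^{d-\kappa n^2/6}\leq T^{d-n}$. In the remaining cases there is a set $\mathcal P$ of $\gg P/\log P$ primes $p\nmid N$ in $[P,2P]$ at which $F$ satisfies the same alternative in \eqref{alt}.

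\emph{Case 1: $|\lambda(p)|\geq1/2$ for $F$ and all $p\in\mathcal P$.} We use the amplifier $|\sum_m\epsilon_m\lambda(m)|^2$ with suitable $|\epsilon_m|=1$, where $m$ runs through the products of $s$ distinct primes in $\mathcal P$. At $F$ it is $\gg P^{2s-\eps}$. On the geometric side of \eqref{pre}, a matrix of height $\asymp M\leq(2P)^s$ occurs $\ll(P^s/M)^{n+\eps}$ times and has determinant $\asymp1$. Lemma \ref{boundA} applies with $a/2$ in place of $a$, and $\frac a2(1+\frac2n)\leq\frac12$. By \eqref{size} the geometric side is
$$\ll T^{d+\eps}P^{s(1-n)}\max_M\,(P^s/M)^nM^{n-1+2/n}\ll T^{d+\eps}P^s .$$
This gives \eqref{last}.

\emph{Case 2: $\lambda'(p)\leq-3/4$ for $F$ and all $p\in\mathcal P$.} For real numbers $\xi_p$, Newton's identities and Young's inequality give (compare \cite{GPRY})
$$\Big(\sum_p\xi_p\Big)^{2s}\leq2(2s)!\sum_{p_1<\ldots<p_{2s}}\xi_{p_1}\cdots\xi_{p_{2s}}+O\Big(\Big(\sum_p\xi_p^2\Big)^s\Big).$$
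Take $\xi_p=\lambda'(p)\ll r_p^2$ for $p\in\mathcal P$, and integrate against $\hat f_\mu\,d\omega$. By \eqref{prim}, H\"older's inequality and \eqref{satake},
\begin{equation}\label{final}
P^{2s-\eps}|F(z)|^2\ll\sum_mm^{1-n}\Big|\sum_{\hgt(\gamma)=m}f_\mu(z^{-1}\gamma z)\Big|+P^s\max_{\substack{p\in\mathcal P\\ k<2s+n}}\frac{|\mathcal S_{p^k}(f_\mu)|}{p^{k(n-1)}},
\end{equation}
where $m$ runs through the products of $2s$ distinct primes in $\mathcal P$. We have to bound the right hand side by $T^{d+\eps}P^s$.

If $n<n_0$, then $a(1+2/n)=1/2$. By Lemma \ref{boundA} and \eqref{size}, the sum of $|f_\mu(z^{-1}\gamma z)|$ over $\gamma\in\SL_n(\Q)$ of height at most $M\leq T^{an/2}$ is $\ll M^{n-1}T^{d+\eps}$. So both the sum and the maximum in \eqref{final} are $\ll T^{d+\eps}$.

If $n\geq n_0$, we split $f_\mu=f_{\rm reg}+f_{\rm sing}$. By Proposition \ref{regular} and the second identity in \eqref{prim}, which holds for every function, $f_{\rm reg}$ contributes $O(T^d)$ to both the sum and the maximum. For $f_{\rm sing}$ we take absolute values, drop the congruence condition and fix a shape. Put $\Xi=T^{(2\theta+2/n)dx}\geq1$. By Lemma \ref{boundB}, \eqref{size}, \eqref{sing} and \eqref{choice}, each single $m$ and each $p^k$ contributes $\ll T^{d+\eps}\Xi^{-1}$. This is enough for the maximum, and it bounds the sum over $m$ by $T^{d+\eps}P^{2s}\Xi^{-1}$. On the other hand, Lemma \ref{boundA} with $M=(2P)^{2s}$ bounds the same sum by $T^{d+\eps}\Xi$. The geometric mean of these two bounds is $T^{d+\eps}P^s$. This proves \eqref{last}, and hence \eqref{eigen}.

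Finally, let $\delta<\delta'<\delta_n$. If $T\leq N^{\eta_0}$, the theorem follows from Proposition \ref{level}. Otherwise \eqref{eigen} gives
$$F(z)\ll N^\eps\lambda_F^{d/4-\delta'}\ll N^{\eps-2\eta_0(\delta'-\delta)}\lambda_F^{d/4-\delta}.$$
So Theorem \ref{thm1} holds with $\eta=\eta_0\min(1,\delta'-\delta)$.

\end{document}
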